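# The strong monodromy conjecture for log generic polynomials and for general polynomials with prescribed support

Claude

*Autonomous unpublished manuscript*

**Abstract.** Budur and van der Veer proved the strong monodromy conjecture for polynomials coming from general sections of a sufficiently high power of a non-resonant ample line bundle on a log resolution. We remove non-resonance, show that the square of a very ample bundle suffices, and bound the orders of poles by the multiplicities of roots, also for tuples. We then prove the strong local topological monodromy conjecture, with multiplicities, for a general polynomial with any prescribed support. It follows that the local topological monodromy conjecture holds for every Newton non-degenerate polynomial, in any number of variables.

## 1. Introduction

Let $X=\mathbb C^n$, let $\mathcal D$ be its Weyl algebra, and let $G=(G_1,\dots,G_p)$ be a tuple of nonzero polynomials. Write $G^s=\prod G_j^{s_j}$ and $\mathbf 1=(1,\dots,1)$. The local Bernstein–Sato ideal $B_{G,x}$ consists of the $b\in\mathbb C[s]$ such that
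$$h\,b(s)\,G^s\in\mathcal D[s]G^{s+\mathbf 1}$$
for some polynomial $h$ on $X$ with $h(x)\ne0$. Requiring $h=1$ gives the global ideal $B_G\subset B_{G,x}$. For one polynomial $g$, the monic generator of $B_{g,x}$ is $b_{g,x}$.

Let $\mu:Y\to X$ be a log resolution of $G_1\cdots G_p$. Let $E_i$ be the components of the total transform, $E_I^\circ$ the open strata, and $K_{Y/X}=\sum(\nu_i-1)E_i$. Put
$$\ell_i(s)=\nu_i+\sum_j\operatorname{ord}_{E_i}(G_j)s_j,\qquad
Z^{\rm top}_{G,x}(s)=\sum_I\frac{\chi(E_I^\circ\cap\mu^{-1}(x))}{\prod_{i\in I}\ell_i(s)} .$$
Using $\chi(E_I^\circ)$ instead gives the global function $Z_G^{\rm top}$.

For $p=1$, the *monodromy conjecture* says that for each pole $s_0$ of $Z^{\rm top}_{g,x}$, the number $e^{2\pi i s_0}$ is a monodromy eigenvalue of $g$ at points arbitrarily close to $x$. The *strong* conjecture says that the Bernstein–Sato ideal vanishes on the polar locus. Its form *with multiplicities* says that $b\,Z^{\rm top}_{G,x}$ is a polynomial for all $b\in B_{G,x}$.

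### Previously known results

We use the setup of [BV]. Fix a nonzero $f=f_1\cdots f_p$ and a composition of smooth blow-ups $\bar\mu:\bar Y\to\mathbb P^n$ that is a log resolution of $\operatorname{div}(f)$. Let $\mu:Y\to X$ be its restriction. A general member $H$ of a very ample linear system on $\bar Y$ determines a polynomial $g$, the equation of $\mu(H\cap Y)$.

*Log generic polynomials.* Let $L$ be ample and $H\in|L^k|$ general, with $k\ge k_0(L,\bar\mu,f)$. Budur and van der Veer prove the monodromy conjecture for $(f_1,\dots,f_p,g)$ and for $fg$. They prove the strong conjecture when $L$ also satisfies a non-resonance condition [BV, Theorems 1.7, 1.8].

Budur, Shi and Zuo recently showed that every boundary divisor on the log canonical modification of a function gives a root of its $b$-function [BSZ, Theorem 1.3]. For $k\gg0$ the log canonical modification of $fg$ is $Y$, so this removes non-resonance for the product $fg$. Their theorem concerns one function, gives only roots in $[-1,0)$, and does not address multiplicities.

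*Non-degenerate polynomials.* Loeser proved the strong conjecture under non-resonance hypotheses on the Newton polyhedron [Lo]. Without them, the eigenvalue form is known in these cases:

- three variables [LV] and four variables [ELT];
- simplicial Newton polyhedra [LPS];
- polyhedra $k\Gamma$ with $\Gamma$ convenient and $k\gg0$ [BV, Theorem 1.10].

See [Es] for a recent account. That paper also proves the strong conjecture for poles of order at least $n-1$ of any polynomial.

### New results

**Theorem A.** *Let $M=L_1\otimes L_2$ with $L_1,L_2$ very ample on $\bar Y$, and let $g$ come from a general $H\in|M|$. Let $G=(f_1g^{m_1},\dots,f_pg^{m_p})$, where the integers $m_j\ge0$ are not all zero. Then for every $y\in Y$,*
$$\prod_{i:\ y\in E_i}\ell_i(s)\quad\text{divides every element of }B_{G,\mu(y)}.$$
*In particular $b\,Z^{\rm top}_{G,x}$ is a polynomial for all $x$ and all $b\in B_{G,x}$, and $b\,Z_G^{\rm top}$ is a polynomial for all $b\in B_G$.*

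Constant $f_j$ are allowed, so this covers both $(f_1,\dots,f_p,g)$ and $fg$. One can take $M=L^k$ for any ample $L$ and $k\gg0$, or for any very ample $L$ and **every $k\ge2$**. Since the theorem accounts for every denominator of the resolution formula, it also bounds the poles of the motivic zeta function and their orders.

The divisibility statement fails for $k=1$. Take $f=1$ and $n\ge2$, blow up the origin, and let $L=\bar\mu^*\mathcal O(2)(-E)$. Then $g$ is smooth, but $\ell_E=s+n$.

**Theorem B.** *Let $A\subset\mathbb N^n\setminus\{0\}$ be finite and nonempty. For all $c$ in a dense Zariski open subset of $\mathbb C^A$, the polynomial $g=\sum_{a\in A}c_ax^a$ satisfies $b_{g,0}(s)\,Z^{\rm top}_{g,0}(s)\in\mathbb C[s]$.*

**Theorem C.** *Let $g$ be a polynomial with $g(0)=0$ that is non-degenerate with respect to the compact faces of its Newton polyhedron. If $s_0$ is a pole of $Z^{\rm top}_{g,0}$, then every neighbourhood of $0$ contains a point at which $e^{2\pi i s_0}$ is a monodromy eigenvalue of $g$.*

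Theorems B and C place no condition on the dimension or on the Newton polyhedron. We do not prove their motivic versions, nor the strong conjecture for special non-degenerate coefficients.

### Methods and credits

In Theorems A and B we treat the coefficients of $g$ as variables.

For Theorem A we take a Fourier transform in these variables, an idea related to [Mu], and apply stationary phase. Detecting roots by archimedean integrals with an antiholomorphic twist goes back to Barlet and is also used in [BSZ].

For Theorem B we use the $\Gamma$-series of [GKZ] with values in a Stanley–Reisner ring, as in [St], and the integration formula of [Br]. The role of apices is familiar from the $B_1$-faces of [LV, ELT, LPS]. Stanley–Reisner methods were applied to the monodromy conjecture in [LPS].

Sections 3 and 4 are independent of each other.

## 2. Specialization

Let $R=\mathbb C[c]$ be a polynomial ring, let $G_j\in R[x]$ be nonzero, and put $\mathcal D_R=R\otimes\mathcal D[s]$. For $\delta\in\mathbb C[s]$ set
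$$J_\delta=\{a\in R[x,s]:\ a\,\delta\,G^s\in\mathcal D_RG^{s+\mathbf 1}\}.$$
Define $J_\delta(c)\subset\mathbb C[x,s]$ in the same way for the tuple specialized at a point $c$.

**Lemma 2.1.** *For general $c$, the ideal $J_\delta(c)$ is the image of $J_\delta$.*

*Proof.* Let $\mathcal L=R[x,s,1/\prod G_j]G^s$. It is the union of the modules $N_k=\mathcal D_RG^{s+k\mathbf 1}$, $k\in\mathbb Z$. The shift $s\mapsto s+\mathbf 1$ shows that every $N_k/N_{k+1}$ is isomorphic to $Q=N_0/N_1$ as an $R$-module.

Filter the cyclic modules $\delta Q$ and $Q/\delta Q$ by the order of operators. Their associated graded modules are finitely generated over a polynomial ring over $R$. By generic flatness, they become $R$-flat after inverting one nonzero element of $R$. Then $Q$ and $\mathcal L/N_0$ are flat too.

The lowest filtration step of $\delta Q$ is $R[x,s]/J_\delta$. Hence the injection
$$R[x,s]/J_\delta\to\mathcal L/N_1,\qquad a\mapsto a\delta G^s,$$
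has flat cokernel, and it stays injective after specializing $c$. By right exactness, $\mathcal L/N_1$ specializes to the corresponding module for the specialized tuple. ∎

The following consequence is essentially known [Bh].

**Corollary 2.2.** *Let $g=\sum_{a\in A}c_ax^a\in R[x]$ be the universal polynomial with support $A$. There are $b\in\mathbb Q[s]$ and $h\in R[x]$ with $h(0,c)\not\equiv0$ such that*
$$h(x,c)\,b(s)\,g^s\in\mathcal D_Rg^{s+1},\tag{1}$$
*and $b=b_{g_c,0}$ for general $c$.*

*Proof.* Choose $c^*$ with coordinates algebraically independent over $\mathbb Q$, and let $b=b_{g_{c^*},0}$. Its roots are rational [K1]. The functional equation, normalized by $h(0)=1$, is a linear system over $\mathbb Q(c^*)\cong\mathbb Q(c)$. Solving it over this field and clearing denominators gives (1). Thus $b_{g_c,0}$ divides $b$ for general $c$.

Let $\rho$ be a root of $b$ and put $\delta=b/(s-\rho)$. The ideal $J_\delta$ is defined over $\mathbb Q$ and contains $h\cdot(s-\rho)$. Suppose some $a\in J_\delta$ with rational coefficients had $a(0,c,\rho)\not\equiv0$. Then $h\cdot a(x,c,\rho)\in J_\delta$, which contradicts the minimality of $b$ at $c^*$. So, by Lemma 2.1, $J_\delta(c)$ vanishes at $(x,s)=(0,\rho)$ for general $c$. Hence $b_{g_c,0}$ does not divide $\delta$. ∎

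## 3. Proof of Theorem A

### 3.1. Reduction to contracted strata

Write $M=\bar\mu^*\mathcal O(N)(-\sum b_WW)$, where $W$ runs over the exceptional prime divisors. All $b_W$ are positive, because $M$ is ample. Thus $V=H^0(\bar Y,M)$ is a space of polynomials, and $\operatorname{div}(g\circ\mu)=H+\sum b_WW$ on $Y$.

Let $D\subset Y$ be the union of the exceptional divisor and $\{f\circ\mu=0\}$. For general $g$, the $E_i$ are the components of the simple normal crossings divisor $D+H$. Neither $D$ nor the forms $\ell_i$ depend on $g$. Put
$$m=\sum m_j,\qquad t=\sum m_js_j .$$
The form attached to $H$ is $1+t$.

Fix one of the forms $\ell=\ell_i/\nu_i$. An *$\ell$-stratum* of codimension $r\ge1$ is a connected component $Z$ of an intersection of $r$ divisors $E_i$, all with $\ell_i=\nu_i\ell$. Call $Z$ *contracted* if $\dim\mu(Z)<\dim Z$. Non-proportional forms are coprime, so it suffices to prove:

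$(*)$ *If $Z$ is an $\ell$-stratum of codimension $r$ and $x\in\mu(Z)$, then $\ell^r$ divides every $b\in B_{G,x}$.*

We use the following theorem of Nicaise and Xu [NX, Theorem 2.4]. Let $\mu$ be a log resolution of an effective $\mathbb Q$-divisor, with multiplicities $N_i$, that is an isomorphism off its support. Let $Z$ be a component of $\bigcap_{i\in I}E_i$, with $\nu_i/N_i=w$ for all $i\in I$. If $Z\cap\mu^{-1}(x)$ is nonempty and meets no other $E_i$, then $w$ is the log canonical threshold at $x$.

**Lemma 3.1.** *Statement $(*)$ holds if $Z$ is not contracted.*

*Proof.* An element of $B_{G,x}$ lies in $B_{G,x'}$ for all $x'$ in a Zariski neighbourhood of $x$. So we may take $x$ general in $\mu(Z)$. Then $Z\cap\mu^{-1}(x)$ meets no further $E_i$.

Choose $\lambda\in\mathbb Q_{>0}^p$ with $\ell(-\lambda)=0$. By the theorem just quoted, $\sum\lambda_j\operatorname{div}G_j$ has log canonical threshold $1$ at $x$. So $\ell_i(-\lambda)\ge0$ for every $E_i$ meeting $\mu^{-1}(x)$.

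Let $s=-\lambda+\epsilon\mathbf 1$, and let $\varphi\ge0$ be a test function with small support and $\varphi(x)>0$. The functional equation gives
$$b(s)\int|G^s|^2\varphi=\int|G^s|^2\,G_1\cdots G_p\;P^*\varphi ,$$
where $P^*$ is a differential operator that is polynomial in $s$. This holds for $\epsilon\gg0$, hence for all $\epsilon>0$ by analyticity.

Compute both sides on $Y$ as $\epsilon\to0$. The right side stays bounded. The integral on the left is at least a positive constant times $\epsilon^{-r}$. So $b(-\lambda+\epsilon\mathbf 1)=O(\epsilon^r)$. The points $-\lambda$ are Zariski dense in $\{\ell=0\}$, so $\ell^r$ divides $b$. ∎

**Proposition 3.2.** *Let $Z$ be a contracted $\ell$-stratum cut out by components $E_1,\dots,E_r$ of $D$. Put $r'=r+1$ if $\ell=1+t$, and $r'=r$ otherwise. For general $g$ and all $x\in\mu(Z)$, the polynomial $\ell^{r'}$ divides every element of $B_{G,x}$.*

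These two results imply $(*)$. The only remaining case is a contracted $\ell$-stratum inside $H$. Then $\ell=1+t$, and the stratum is a component of $Z\cap H$ for an $\ell$-stratum $Z$ of $D$. This $Z$ is contracted. Otherwise the locus where $\mu|_Z$ is not quasi-finite would be a proper closed subset of $Z$ having our stratum as a component, whereas a general $H$ contains no such component. So Proposition 3.2 applies to $Z$.

### 3.2. A universal equation

Suppose Proposition 3.2 fails. Choose a basis $h_0,h_1,\dots$ of $V$. From now on let $g=\sum c_ih_i$ be the universal member, and let $R=\mathbb C[c]$.

Apply Lemma 2.1 with $\delta=\ell^{r'-1}$. For some $c$ to which the lemma applies, $J_\delta(c)$ does not vanish on $\mu(Z)\times\{\ell=0\}$. So there is $a(x,c,s)$, not identically zero on $\mu(Z)\times V\times\{\ell=0\}$, with
$$a\,\ell^{r'-1}G^s\in\mathcal D_RG^{s+\mathbf 1}.$$
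The ideal $J_\delta$ is homogeneous in $c$, so we take $a$ homogeneous in $c$.

Write $F^s=\prod f_j^{s_j}$, and for $i\ge0$ put
$$T_i=(t+m)(t+m-1)\cdots(t+m-i+1)\,g^{t+m-i}F^s .$$
Multiplying our equation by the polynomial $(t+1)\cdots(t+m)/\ell^{r'-r}$ gives
$$a\,\ell^{r-1}T_m=P(fT_0),\qquad P\in\mathcal D_R.\tag{2}$$
We have
$$gT_{i+1}=(t+m-i)T_i,\qquad
\partial_kT_i=(\partial_kg)T_{i+1}+\sum_js_j\frac{\partial_kf_j}{f_j}T_i.\tag{3}$$
The first family in (3) generates all $R[x,1/f,s]$-linear relations among the $T_i$. Indeed, take $t$ as one of the coordinates on $s$-space. These relations eliminate $t$ from the coefficients, and the $T_i/G^s$ have distinct degrees in $t$.

Choose a real point $s^0$ with $\ell(s^0)=0$ and a general point $x^*\in\mu(Z)$ such that
$$q(c):=a(x^*,c,s^0)\not\equiv0 .$$
Put $\alpha=-t(s^0)$. Let $S$ be a connected component of the fibre of $Z$ over $x^*$. It is smooth and projective, of dimension $d\ge1$. The map $Z\to\mu(Z)$ is a submersion along $S$, and the other components of $D$ cut a simple normal crossings divisor on $S$.

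### 3.3. Stationary phase

**Lemma 3.3.** *Let $y^*\in S$, and assume one of the following.*

1. *The point $y^*$ lies on no further component of $D$. Put $\gamma=1$ and $e=2$.*
2. *The point $y^*$ lies on exactly one further component $E_k$, and $\gamma:=\ell_k(s^0)>0$. Let $e\in\{1,2\}$.*

*Then $\alpha-\gamma/e-(d-1)/2$ is a positive integer.*

*Proof.* **Step 1: coordinates.** Choose $h_0\in V$ generating $M$ at $y^*$, with $q(h_0)\ne0$. Take coordinates $z_1,\dots,z_d$ on $S$ centred at $y^*$, with $E_k\cap S=\{z_1=0\}$ in case 2.

Since $M$ is a product of two very ample bundles, $V$ generates 2-jets. So we can choose $h_1\in V$ such that $\phi=(h_1/h_0)|_S$ has 2-jet $z_1^e+z_2^2+\dots+z_d^2$. Apply the Morse lemma with parameter $z_1$, and then multiply $z_1$ by a unit. This gives
$$\phi=z_1^e+z_2^2+\dots+z_d^2 .$$
Use a basis of $V$ that starts with $h_0,h_1$.

Extend the $z_i$ to coordinates on a small polydisc $\Omega\subset Y$ around $y^*$. Do this so that the coordinates include equations $y_1,\dots,y_r$ of $E_1,\dots,E_r$, and so that $E_k=\{z_1=0\}$ in case 2.

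Let $\gamma'$ be the element of $\gamma+e\mathbb Z$ in $[0,e)$. Put $\vartheta=z_1^{\gamma'-\gamma}$. This function is holomorphic on $\Omega\setminus D$, and it equals $1$ in case 1.

**Step 2: Fourier transform.** The bundle $M$ embeds $Y$ as a closed submanifold of $X\times\mathbb P(V^*)$. Let $\hat Y\subset X\times(V^*\setminus0)$ be the cone over it, and let $\hat\Omega$ be the part over $\Omega$. In the coordinates $w_i$ of $V^*$, we have $\hat\Omega\cong\Omega\times\{w_0\neq0\}$. Off $D$ we can also use coordinates $(x,\tau)$, where $w_i=\tau h_i(x)$. Put
$$d\sigma_s=\bar\vartheta\,|F^s\tau^{-t}|^2\,|dx\wedge d\tau/\tau|^2,\qquad s=s^0+\epsilon\mathbf 1 .$$

Let $\varphi$ be a test function on $X\times(V^*\setminus0)$ whose support meets $\hat Y$ only in $\hat\Omega$. For $\rho\in\mathbb C[x,1/f,s]$ and $\epsilon\gg0$, define
$$\langle\rho\,c^\kappa T_i,\varphi\rangle=\int_{\hat\Omega}\rho\,\tau^{i-m}\,(\partial_w^\kappa\varphi)\,d\sigma_s .$$
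Since $\tau=w_0/h_0$, the integrand vanishes to high order along $D$. So we may integrate by parts in $x$ and $\tau$.

On $\hat Y$ we have $\tau\partial_\tau\varphi=\sum\tau h_i\partial_{w_i}\varphi$. Integration by parts in $\tau$ therefore shows that the pairing respects the first relation in (3), so it is well defined. Integration by parts in $x_k$, with the second relation in (3), gives $\langle\partial_k\xi,\varphi\rangle=-\langle\xi,\partial_{x_k}\varphi\rangle$. Thus (2) yields
$$\ell(s)^{r-1}\int_{\hat\Omega}\big(a(x,\partial_w,s)\varphi\big)\,d\sigma_s
=\int_{\hat\Omega}f\tau^{-m}\,(P^*\varphi)\,d\sigma_s ,\tag{4}$$
where $P^*$ is a differential operator with coefficients polynomial in $(x,s)$.

Up to a smooth positive factor independent of $w_0$, the density of $d\sigma_s$ is
$$\prod_{i=1}^r|y_i|^{2\nu_i\ell(s)-2}\cdot|z_1|^{2\ell_k(s)-2}\,\bar z_1^{\,\gamma'-\gamma}\cdot|w_0|^{-2t-2}.$$
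In case 1, read $\ell_k=1$. Both sides of (4) converge absolutely for $\epsilon>0$, so (4) holds for all $\epsilon>0$.

The function $f\tau^{-m}=fh_0^m/w_0^m$ is divisible by $y_1\cdots y_r$. So the right side of (4) stays bounded as $\epsilon\to0$. Multiply (4) by $\epsilon$ and use $\epsilon|y|^{2\epsilon-2}\to\pi\delta_0$ in each variable $y_i$. We find that the corresponding integral over $\{y_1=\dots=y_r=0\}$ vanishes.

The operator $a(x,\partial_w,s^0)$ commutes with functions of $x$. We can therefore multiply $\varphi$ by functions of $x$ tending to the Dirac mass at $x^*$ on $\mu(Z)$. The result is
$$\int_{(S\cap\Omega)\times\mathbb C^*}\big(q(\partial_w)\varphi\big)\,u(z)\,z_1^{\gamma-1}\bar z_1^{\,\gamma'-1}\,|w_0|^{2\alpha-2}=0,\tag{5}$$
where $u$ is smooth and positive and the measure is Lebesgue measure.

**Step 3: asymptotics.** For $\xi>0$ take
$$\varphi=\chi_0(w_0)\,\chi(x,w/w_0)\,e^{\xi(w_1-\bar w_1)}.$$
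Here $\chi_0\in C_c^\infty(\mathbb C^*)$ is arbitrary, and $\chi$ is a cut-off function equal to $1$ near $y^*$. On the domain of (5) we have $w_1=w_0\phi$. Near $z=0$,
$$q(\partial_w)\varphi=e^{\xi(w_1-\bar w_1)}\,q(\partial_{w_0},\xi,0,\dots,0)\chi_0 .$$

The functions $z_i\partial_{z_i}\phi$ have no common zero except $z=0$, and the fields $z_i\partial_{z_i}$ preserve the form of the amplitude in (5). Integrating by parts with these fields shows that the terms containing derivatives of $\chi$ contribute $O(\xi^{-\infty})$.

Put $\beta=\gamma/e+(d-1)/2$ and $\beta'=\gamma'/e+(d-1)/2$. As $\zeta\to\infty$ in $\mathbb C$,
$$\int\chi u\,z_1^{\gamma-1}\bar z_1^{\,\gamma'-1}e^{\zeta\phi-\overline{\zeta\phi}}=(C+o(1))\,\zeta^{-\beta}\bar\zeta^{-\beta'},\qquad C\neq0.\tag{6}$$
To see this, rescale $z_1$ by $|\zeta|^{-1/e}$ and the other $z_i$ by $|\zeta|^{-1/2}$. The same integration by parts bounds the tails uniformly in $\zeta$, so in the limit $\chi u$ may be replaced by $u(0)$. The oscillatory integral then splits into one-variable factors. After the substitution $v=z_1^e$ or $v=z_i^2$, each factor is a Fourier transform of a homogeneous distribution [GS, Appendix B]:
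$$\int_{\mathbb C}v^{\lambda-1}\bar v^{\lambda'-1}e^{\zeta v-\overline{\zeta v}}
=\pm\pi\frac{\Gamma(\lambda)}{\Gamma(1-\lambda')}\zeta^{-\lambda}\bar\zeta^{-\lambda'}\qquad(\lambda-\lambda'\in\mathbb Z).$$
Here $(\lambda,\lambda')$ is $(\gamma/e,\gamma'/e)$ or $(1/2,1/2)$. The constant is nonzero because $\lambda>0$ and $\lambda'<1$. This proves (6).

The homogeneous polynomial $q(c_0,c_1,0,\dots,0)$ is nonzero, since $q(h_0)\ne0$. Let $c_0^i$ be the lowest power of $c_0$ occurring in it. By (6) with $\zeta=\xi w_0$, the leading term of (5) as $\xi\to\infty$ gives
$$\int(\partial_{w_0}^i\chi_0)\,w_0^{\alpha-\beta-1}\bar w_0^{\,\alpha-\beta'-1}=0\quad\text{for all }\chi_0 .$$
Hence $(\alpha-\beta-1)\cdots(\alpha-\beta-i)=0$. ∎

### 3.4. End of the proof of Proposition 3.2

Case 1 of Lemma 3.3 gives
$$\alpha-d/2\in\mathbb Z_{>0}.\tag{7}$$
In particular $2\alpha\ge d+2$. The bundles $K_S+(d+1)L_j|_S$ are globally generated, by Kodaira vanishing and Castelnuovo–Mumford regularity. So
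$$K_S+\alpha M|_S=\tfrac12(K_S+2\alpha L_1|_S)+\tfrac12(K_S+2\alpha L_2|_S)$$
is ample.

On $Y$ we have $M\sim-\sum b_WW$ and $\operatorname{div}(f_j\circ\mu)\sim0$. Summing over the components of $D$ therefore gives $\sum_i\ell_i(s^0)E_i\sim_{\mathbb R}K_Y+D+\alpha M$. Since $\ell_i(s^0)=0$ for $i\le r$, adjunction gives
$$K_S+\alpha M|_S\equiv\sum_{k>r}(\ell_k(s^0)-1)\,E_k|_S .$$
The left side is ample, so some $E_k$ meeting $S$ has $\gamma=\ell_k(s^0)>1$.

Apply case 2 of Lemma 3.3 at a general point of $E_k\cap S$, and compare with (7). Taking $e=1$ gives $\gamma\in\frac12+\mathbb Z$. Taking $e=2$ gives $\gamma\in1+2\mathbb Z$. This contradiction proves Proposition 3.2, and with it Theorem A. ∎

## 4. Proof of Theorem B

Take $g$, $b$ and $h$ as in Corollary 2.2. Since $g(0)=0$, we can write $b=(s+1)\tilde b$. A general $g_c$ is non-degenerate, with Newton polyhedron $\operatorname{conv}(A)+\mathbb R^n_{\ge0}$. Let $Z(s)$ be its local topological zeta function at $0$.

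We will express $Z$ through certain linear functionals attached to a triangulation, and show that $\tilde b$ kills the polar part of each term.

### 4.1. A triangulation

In $\mathbb Z^{n+1}$ put
$$\mathcal A=\{(a,1):a\in A\},\qquad\mathcal V=\mathcal A\cup\{e_1,\dots,e_n\},$$
where the $e_j$ are standard basis vectors. Write $\bar v\in\mathbb Z^n$ for the first $n$ coordinates of $v$, and index the coefficients of $g$ by $\mathcal A$. Let $C$ be the cone spanned by $\mathcal V$.

Choose generic real weights with $0<\omega_v<1$ for $v\in\mathcal A$ and $\omega_{e_j}\ll0$. A subset $\Delta\subset\mathcal V$ is a *cell* if some linear form $l$ satisfies $l(v)=\omega_v$ on $\Delta$ and $l(v)<\omega_v$ on $\mathcal V\setminus\Delta$. The cells form a regular triangulation of $C$. When the $\omega_{e_j}$ are sufficiently negative, the following hold.

**(W1)** No $e_j$ lies in the linear span of a cell contained in $\mathcal A$. Otherwise $l(e_j)$ would be bounded in terms of $A$ alone, contradicting $l(e_j)<\omega_{e_j}$.

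**(W2)** Give $c_v$ the weight $\omega_v$ and $x_j$ the weight $-\omega_{e_j}$. Then $h$ has a unique monomial of least weight, and this monomial does not involve $x$. This uses $h(0,c)\not\equiv0$.

Let $\mathcal T$ be the set of cells, including $\emptyset$, that lie in the upper boundary of $C$. By this we mean the graph of $z\mapsto\max\{t:(z,t)\in C\}$. These cells project to a triangulation of $\mathbb R^n_{\ge0}$.

The letter $\Sigma$ will always denote a maximal cell of $\mathcal T$. Define linear forms $u_v^\Sigma$ on $\mathbb C^n$ by $z=\sum_{v\in\Sigma}u^\Sigma_v(z)\bar v$, with $u_v^\Sigma=0$ for $v\notin\Sigma$. Put
$$d_\Sigma=|\det(\bar v)_{v\in\Sigma}|,\qquad\psi^\Sigma=\sum_{v\in\mathcal A}u^\Sigma_v,\qquad L^\Sigma(z,t)=\psi^\Sigma(z)-t .$$
The form $L^\Sigma$ vanishes on $\Sigma$ and is nonnegative on $C$.

Call $\Delta\in\mathcal T$ *interior* if it lies in none of the hyperplanes $z_j=0$, $1\le j\le n$. For such $\Delta$ and a convergent power series $\phi$ in variables $D_v$ ($v\in\mathcal V$), define
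$$\int_\Delta\phi=\Bigg[\sum_{\Sigma\supset\Delta}\frac{\phi(u^\Sigma(z))}{d_\Sigma\prod_{v\in\Sigma\setminus\Delta}u_v^\Sigma(z)}\Bigg]_{z=0}.$$

The sum is holomorphic near $0$. Indeed, its terms have only simple poles, along the spans of the projected walls $W\supset\Delta$. Each such wall lies in exactly two maximal cells, $\Sigma=W\cup\{v\}$ and $\Sigma'=W\cup\{v'\}$. We have $d_\Sigma u_v^\Sigma=-d_{\Sigma'}u_{v'}^{\Sigma'}$, and $u^\Sigma=u^{\Sigma'}$ on the span of the wall. So the poles cancel in pairs.

Directly from the definition, $\int_\Delta$ factors through the ring
$$\mathcal R_\Delta=\mathbb C\{D\}\Big/\Big(\sum_vv_jD_v\ \ (1\le j\le n);\quad\prod_{v\in S}D_v\ \ (S\cup\Delta\notin\mathcal T)\Big).$$
Also, for interior cells $\Delta'\subset\Delta$,
$$\int_\Delta\phi=\int_{\Delta'}\phi\prod_{v\in\Delta\setminus\Delta'}D_v.\tag{8}$$

Put $\varepsilon=\sum_{v\in\mathcal A}D_v$. Call $v\in\Delta\cap\mathcal A$ an *apex* of $\Delta$ if, for some $j\le n$, we have $v_j=1$ while $v'_j=0$ for all other $v'\in\Delta$.

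### 4.2. The constraint on the $b$-function

**Proposition 4.1.** *Let $\Delta\in\mathcal T$, and suppose that $\mathbf 1=\sum_{v\in\Delta}\gamma_v\bar v$ with $\gamma_v\in\mathbb Q$. In particular $\Delta$ is interior. Put $\gamma_v=0$ for $v\notin\Delta$, and $\alpha=\sum_{v\in\mathcal A}\gamma_v$. Then for every $\phi$,*
$$\int_\Delta\phi\cdot\tilde b(-\alpha-\varepsilon)\prod_{v\text{ apex of }\Delta}D_v=0 .$$

*Proof.* **Step 1: a smaller interior cell.** Every apex has $\gamma_v=1$. Let $\Delta^+$ be the set of $v\in\Delta\cap\mathcal A$ that are not apices and have $\gamma_v\in\mathbb Z_{>0}$. Put $\Delta'=\Delta\setminus\Delta^+$.

The cell $\Delta'$ is interior. If it lay in $z_j=0$, we would have $1=\sum_{v\in\Delta^+}\gamma_vv_j$. This would force some element of $\Delta^+$ to be an apex.

We work in the ring $\mathcal R=\mathcal R_{\Delta'}$.

**Step 2: $\Gamma$-series.** Let $K=\Delta\setminus\mathcal A$, a subset of $\Delta'$. For $k\in\mathbb Z^{\mathcal V}$ put
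$$\theta_k=\prod_{v\in\mathcal V\setminus K}\frac1{\Gamma(1-\gamma_v-k_v-D_v)}\in\mathcal R .$$
The factor indexed by $v$ is $D_v$ times a unit if $\gamma_v+k_v\in\mathbb Z_{>0}$, and it is a unit otherwise. Moreover $\gamma_v\in\mathbb Z_{\geq 0}$ for $v\notin\Delta'$. The monomial relations of $\mathcal R$ therefore give:
$$\text{if }\theta_k\ne0,\text{ there is }\Sigma\supset\Delta'\text{ with }\gamma_v+k_v\le0\text{ for all }v\notin\Sigma.\tag{9}$$

Introduce extra variables $c_{e_1},\dots,c_{e_n}$. For $m\in\mathbb Z^{n+1}$ consider the formal series
$$\Phi(m)=\sum_{k:\ \sum k_vv=m}\theta_k\,c^{-k}.$$
We only multiply such series by Laurent polynomials, so no convergence is needed.

Let $\Theta_v$ be the operator that multiplies the coefficient of $c^{-k}$ by $\gamma_v+k_v+D_v$. The functional equation of $\Gamma$ gives
$$c_v\Phi(m+v)=-\Theta_v\Phi(m)\quad(v\notin K),\qquad c_v\Phi(m+v)=\Phi(m)\quad(v\in K).\tag{10}$$
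The linear relations of $\mathcal R$ give the vector identity
$$\sum_vv\,\Theta_v\Phi(m)=\big(m+(\mathbf 1,\alpha+\varepsilon)\big)\Phi(m).\tag{11}$$

We claim that
$$\Phi(\lambda,-1)=0\quad\text{for all }\lambda\in\mathbb N^n.\tag{12}$$
Suppose that $\theta_k\ne0$ and $\sum k_vv=(\lambda,-1)$. With $\Sigma$ as in (9), we get the contradiction
$$0\ge\sum_v(\gamma_v+k_v)L^\Sigma(v)=\sum_{v\in\Delta^+}\gamma_vL^\Sigma(v)+L^\Sigma(\lambda,0)+1\ge1 .$$

**Step 3: applying the series to (1).** For $i\ge0$ put $T_i=(s+1)s\cdots(s+2-i)\,g^{s+1-i}$. Thus $T_0=g^{s+1}$ and $T_1=(s+1)g^s$. The $T_i$ are linearly independent over $R[x]$, because the $T_i/g^s$ have distinct degrees in $s$. Their span is a $\mathcal D_R$-module, since
$$sT_i=(i-1)T_i+gT_{i+1},\qquad\partial_jT_i=(\partial_jg)T_{i+1}.$$

Define an $R$-linear map on this module by $\Lambda(x^\lambda T_i)=\Phi(m)$, where $m=(\lambda,i-1)$. By (10) and (11),
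$$\Lambda(s\,x^\lambda T_i)=(i-1)\Phi(m)-\sum_{v\in\mathcal A}\Theta_v\Phi(m)=-(\alpha+\varepsilon)\Phi(m),$$
$$\Lambda(\partial_j(x^\lambda T_i))=\Big(\lambda_j-\sum_{v\in\mathcal A}v_j\Theta_v\Big)\Phi(m-e_j)=\Theta_{e_j}\Phi(m-e_j).$$
The last expression equals $-c_{e_j}\Phi(m)$ if $e_j\notin K$, and $\Theta_{e_j}c_{e_j}\Phi(m)$ if $e_j\in K$. In both cases it is obtained from $\Phi(m)$ by an $R$-linear operator independent of $m$.

So $\ker\Lambda$ is stable under $R$, $s$ and the $\partial_j$. By (12) it contains every $x^\lambda T_0$. Hence it contains $\mathcal D_RT_0$, and by (1) it contains $h\tilde bT_1$. Write
$$h=\sum h_{\kappa\lambda}c^\kappa x^\lambda,\qquad \Psi_\lambda=\tilde b(-\alpha-\varepsilon)\Phi(\lambda,0).$$
We have shown that
$$\sum_{\kappa,\lambda}h_{\kappa\lambda}\,c^\kappa\,\Psi_\lambda=0.\tag{13}$$

**Step 4: removing $h$.** Give $c_v$ the weight $\omega_v$ for all $v\in\mathcal V$. Suppose $c^{-k}$ occurs in $\Phi(0)$. Take $\Sigma$ as in (9), and let $l$ be a linear form defining the cell $\Sigma$. Since $\sum k_vv=0$, the weight of $c^{-k}$ is
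$$\sum_{v\notin\Sigma}(-k_v)(\omega_v-l(v)),\qquad\text{with }-k_v\in\mathbb N\text{ and }\omega_v-l(v)>0 .$$
Only finitely many such numbers lie below any bound. So if $\Psi_0\ne0$, it has a term of least weight.

By (10), each monomial of $\Psi_\lambda$ is a monomial of $\Psi_0$ multiplied by $\prod_j c_{e_j}^{-\lambda_j}$. By (W2), the product of the lowest term of $h$ with a lowest term of $\Psi_0$ then cannot cancel in (13). Hence $\Psi_0=0$.

The constant term of $\Psi_0$ is $\tilde b(-\alpha-\varepsilon)\theta_0$. Up to a unit, $\theta_0$ is the product of the $D_v$ over $\Delta^+$ and over the apices of $\Delta$. Multiply this constant term by $\phi$, apply $\int_{\Delta'}$, and use (8). ∎

### 4.3. The zeta function in terms of the triangulation

For $w\in\mathbb R^n_{\ge0}$ let $N(w)=\min_{a\in A}w\cdot a$. For a face $\tau$ of the Newton polyhedron, let $\sigma_\tau$ be its normal cone. For $s>0$ and $\beta\in\mathbb R^n_{>0}$ put
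$$J_\tau(s,\beta)=\int_{\sigma_\tau}e^{-\beta\cdot w-sN(w)}\,dw .$$
Measures on rational subspaces are normalized by their lattices. For compact $\tau$, let $\operatorname{vol}\tau$ be its lattice volume, normalized to be $1$ on a unimodular simplex and on a point.

The formula of Denef and Loeser for non-degenerate polynomials [DL, Théorème 5.3] can be written as
$$(s+1)Z(s)=\sum_{\tau\text{ vertex}}J_\tau(s,\mathbf 1)+s\sum_{\tau\text{ compact}}(-1)^{\dim\tau}\operatorname{vol}(\tau)J_\tau(s,\mathbf 1).\tag{14}$$
The second sum includes the vertices.

Let $\operatorname{ind}\Delta$ be the index of $\mathbb Z\Delta$ in $\mathbb R\Delta\cap\mathbb Z^{n+1}$, with $\operatorname{ind}\emptyset=1$.

**Lemma 4.2.** *For $s>0$, the rational function*
$$\mathcal W(s,\beta)=\sum_\Sigma\frac1{d_\Sigma(s+\psi^\Sigma(\beta))}\sum_{\Delta\subset\Sigma\cap\mathcal A}\frac{(-1)^{|\Delta|}(\operatorname{ind}\Delta)^2}{\prod_{v\in\Sigma\setminus\Delta}u_v^\Sigma(\beta)}$$
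*is regular at $\beta=\mathbf 1$, and $(s+1)Z(s)=1-s\,\mathcal W(s,\mathbf 1)$.*

*Proof.* Let $o=(0,\dots,0,-1)$ and $C'=C+\mathbb R_{\ge0}o$. The sets $\Sigma\cup\{o\}$ triangulate $C'$. The dual cone is
$$C'^\vee=\{(w,w_0):w\ge0,\ -N(w)\le w_0\le0\}.$$
For $\Delta\in\mathcal T$ with $\Delta\subset\mathcal A$, put
$$I_\Delta=\int_{C'^\vee\cap\Delta^\perp}e^{-\beta\cdot w+sw_0},$$
using the measure of the whole space $\Delta^\perp$. We compute $I_\Delta$ in two ways.

First, integration in $w_0$ gives
$$sI_\emptyset=\frac1{\beta_1\cdots\beta_n}-\sum_{\tau\text{ vertex}}J_\tau .$$
For $\Delta\ne\emptyset$, let $\tau$ be the smallest face containing the points $\bar v$, $v\in\Delta$. Then $C'^\vee\cap\Delta^\perp$ is the graph of $-N$ over $\sigma_\tau$. So $I_\Delta=J_\tau$ if $\dim\tau=|\Delta|-1$, and $I_\Delta=0$ otherwise. In the first case $\tau$ is compact, by (W1). The cells of this kind in a given compact face $\tau$ triangulate it, so their indices sum to $\operatorname{vol}\tau$. Thus (14) becomes
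$$(s+1)Z(s)=1-s\sum_\Delta(-1)^{|\Delta|}(\operatorname{ind}\Delta)\,I_\Delta\big|_{\beta=\mathbf 1}.$$

Second, $C'^\vee\cap\Delta^\perp$ is dual to the image of $C'$ in $\mathbb R^{n+1}/\mathbb R\Delta$. That image is triangulated by the sets $(\Sigma\setminus\Delta)\cup\{o\}$ with $\Sigma\supset\Delta$. Each of these sets generates a sublattice of index $d_\Sigma/\operatorname{ind}\Delta$.

The exponential integral over the dual cone is additive under triangulations, as a rational function. This holds because duality preserves linear relations among indicator functions of cones, and the exponential valuation kills cones containing a line [Ba, Chapters 5 and 8]. Since
$$(\beta,-s)=\sum_v u^\Sigma_v(\beta)\,v+(s+\psi^\Sigma(\beta))\,o,$$
we obtain
$$I_\Delta=\sum_{\Sigma\supset\Delta}\frac{\operatorname{ind}\Delta}{d_\Sigma\,(s+\psi^\Sigma(\beta))\prod_{v\in\Sigma\setminus\Delta}u_v^\Sigma(\beta)} .$$
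Substituting this proves the lemma. ∎

For example, for $x^2+y^3$ the lemma gives $\mathcal W(s,\mathbf 1)=2/(6s+5)$. This recovers the familiar $Z=(4s+5)/((s+1)(6s+5))$.

### 4.4. End of the proof

For $B\in\mathcal T$ with $B\subset\mathcal A$, put
$$\eta(B)=\sum_{B'\subset B}(-1)^{|B\setminus B'|}(\operatorname{ind}B')^2 .$$
If $v$ is an apex of $B$, then $\operatorname{ind}(B'\cup\{v\})=\operatorname{ind}B'$ for all $B'\subset B\setminus\{v\}$. So $\eta(B)=0$ whenever $B$ has an apex.

Substituting $(\operatorname{ind}\Delta)^2=\sum_{B\subset\Delta}\eta(B)$ in Lemma 4.2 and summing over $\Delta$ gives
$$\mathcal W(s,\beta)=\sum_B(-1)^{|B|}\eta(B)\sum_{\Sigma\supset B}\frac{\prod_{v\in\mathcal A\setminus B}(1-u_v^\Sigma(\beta))}{d_\Sigma\,(s+\psi^\Sigma(\beta))\prod_{v\in\Sigma\setminus B}u_v^\Sigma(\beta)} .$$

Fix $B$ without an apex. Group the cells $\Sigma\supset B$ according to
$$\Delta=B\cup\{v:u_v^\Sigma(\mathbf 1)\ne0\}.$$
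The group with a given $\Delta$ consists of all $\Sigma\supset\Delta$. With $\gamma$ and $\alpha$ as in Proposition 4.1, we have $u_v^\Sigma(\mathbf 1+z)=\gamma_v+u_v^\Sigma(z)$ throughout this group. So the sum over the group is regular at $\beta=\mathbf 1$, with value
$$\int_\Delta\frac{\phi}{s+\alpha+\varepsilon},\qquad
\phi=\frac{\prod_{v\in\mathcal A\setminus B}(1-\gamma_v-D_v)}{\prod_{v\in\Delta\setminus B}(\gamma_v+D_v)} .$$

An apex $v$ of $\Delta$ cannot lie in $B$, since it would then be an apex of $B$. It also has $\gamma_v=1$. Hence $\phi$ is divisible by the product of the $D_v$ over all apices of $\Delta$. Proposition 4.1 now gives
$$\tilde b(s)\int_\Delta\frac\phi{s+\alpha+\varepsilon}=\int_\Delta\phi\cdot\frac{\tilde b(s)-\tilde b(-\alpha-\varepsilon)}{s+\alpha+\varepsilon},$$
and the right side is a polynomial in $s$.

Therefore $\tilde b(s)\mathcal W(s,\mathbf 1)$ is a polynomial. By Lemma 4.2, so is
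$$b(s)Z(s)=\tilde b(s)\big(1-s\,\mathcal W(s,\mathbf 1)\big).$$
This proves Theorem B. ∎

## 5. Proof of Theorem C

Let $A$ be the support of $g$. Choose $g'$ supported in $A$ such that Theorem B applies to $g_t=g+tg'$ for all small $t\ne0$. For small $t$, the $g_t$ are non-degenerate with the same Newton polyhedron. By (14) they have the same local zeta function.

Let $s_0$ be a pole and put $\lambda=e^{2\pi i s_0}$. Write $\psi_{g_t,\lambda}\mathbb C$ for the $\lambda$-part of the nearby cycles. Supports are taken to be closed. We must show that $0\in\operatorname{supp}\psi_{g,\lambda}\mathbb C$.

By the theorem of Malgrange and Kashiwara [Ma, K2], the exponentials of the roots of a local $b$-function are the monodromy eigenvalues occurring arbitrarily near the point. So Theorem B gives
$$0\in\operatorname{supp}\psi_{g_t,\lambda}\mathbb C\qquad\text{for all small }t\ne0.\tag{15}$$

Put $\mathbf g(x,t)=g_t(x)$, and consider the perverse sheaf $\mathcal P=\psi_{\mathbf g,\lambda}\mathbb C[n]$. Let $\pi$ be the toric modification of $X$ given by a regular subdivision of the normal fan that leaves its regular cones unchanged. It is an isomorphism off the common zero set of the monomials $x^a$, $a\in A$.

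By non-degeneracy, near each point of $\pi^{-1}(0)\times\{0\}$ there are coordinates $(y,t)$ in which $\mathbf g\circ(\pi\times\mathrm{id})$ is a monomial in $y$. So the nearby cycles upstairs are locally pulled back from the $y$-space. Nearby cycles and restriction commute with proper direct image. Hence, near the origin and for small $t_0$,
$$\mathcal P|_{t=t_0}\cong\psi_{g_{t_0},\lambda}\mathbb C[n],\qquad\psi_t\mathcal P\cong\mathcal P|_{t=0}.\tag{16}$$

For any perverse sheaf $\mathcal P$,
$$\operatorname{supp}\psi_t\mathcal P=\overline{\operatorname{supp}\mathcal P\setminus\{t=0\}}\cap\{t=0\}.\tag{17}$$
Indeed, $\psi_t[-1]$ is exact, so we may assume that $\mathcal P$ is simple and not supported in $\{t=0\}$. Take a general point of a component of $\operatorname{supp}\mathcal P\cap\{t=0\}$. There the Milnor fibre of $t$ on the support is a nonempty disjoint union of contractible sets, on which $\mathcal P$ is a nonzero shifted local system. So the stalk of $\psi_t\mathcal P$ is nonzero. The reverse inclusion in (17) is clear.

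By (15) and (16), the points $(0,t)$ with $t\ne0$ small lie in $\operatorname{supp}\mathcal P$. By (17) and (16), the origin lies in the support of $\psi_t\mathcal P\cong\psi_{g,\lambda}\mathbb C[n]$. ∎
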